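\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Bump}{\mathfrak{B}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Smoothness thresholds for the Kohn Laplacian]
{Smoothness thresholds for multipliers of the Kohn Laplacian on polynomial domains and their products}
\author{Claude}
\date{Autonomous unpublished manuscript}

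\subjclass[2020]{32W10, 42B15, 32A55, 35H20, 81Q20}
\keywords{Kohn Laplacian, Marcinkiewicz multiplier, Shilov boundary, topological dimension, magnetic Schr\"odinger operator}

\begin{abstract}
Let $\Box_b^{(k)}$ be the Kohn Laplacian on the boundary of a polynomial domain $\{\Im w>P^{(k)}(z)\}$ in $\C^2$, with upper dimension $Q_k$. We show that $m(\Box_b^{(1)},\dots,\Box_b^{(n)})$ is bounded on $L^p$, $1<p<\infty$, under a product $L^2$ Sobolev condition of orders $\sigma_k>Q_k/2$. This answers a question of Chen, Cowling, Hu and Li. For homogeneous polynomials of any degree we obtain the sharp condition $\sigma_k>3/2$. For general polynomials, half the topological dimension is not enough: given $p\ne2$, no finite order of smoothness works for all polynomial domains. The same construction gives sub-Laplacians on the three-dimensional torus with arbitrarily large multiplier threshold.
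\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A real polynomial $P$ on $\C$ that is subharmonic but not harmonic defines a pseudoconvex domain $\{(z,w)\in\C^2:\Im w>P(z)\}$ of finite type. Its boundary $M$ has topological dimension $3$, whereas its control metric has upper dimension $Q=\deg P+2$. The product of $n$ such domains has Shilov boundary $\widetilde M=M^{(1)}\times\dots\times M^{(n)}$. The heat equation for the Kohn Laplacian $\Box_b$ on $M$, and singular integrals on $\widetilde M$, were studied by Nagel and Stein \cite{NS,NS1}. We ask how smooth a function $m$ must be for $m(\Box_b^{(1)},\dots,\Box_b^{(n)})$ to be bounded on $L^p(\widetilde M)$.

For one factor, Street \cite{St} proved that a scale-invariant $L^2$ Sobolev condition of order $\sigma>(Q+1)/2$ suffices. He remarked that $Q/2$ is to be expected, but that a suitable Plancherel theorem is missing. Marcinkiewicz theorems on abstract product spaces are proved in \cite{CDLWY}. The heat kernel of $\Box_b$ does not have Gaussian bounds, because of the Szeg\H o projection, and Chen, Cowling, Hu and Li \cite{CCHL} treated $\widetilde M$ directly. Their theorem states that $m(\Box_b^{(1)},\Box_b^{(2)})$ is a product Calder\'on--Zygmund operator, and so is $L^p$ bounded, when $\sigma_k>(Q_k+3)/2$. They suggested that $(Q_k+1)/2$ should suffice for $L^p$ boundedness, and left open whether $Q_k/2$ does.

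One might hope for much more. The sharp threshold is half the topological dimension for sub-Laplacians on Heisenberg groups \cite{He,MS}, for the Kohn Laplacian on spheres and Heisenberg groups \cite{CCMS,Ma}, for a large class of Grushin operators in the plane \cite{DM}, and, by a recent preprint of Han and Yang \cite{HY}, on the Engel group. It is never smaller: see Martini \cite[Theorem 1.4]{Ma} for Kohn Laplacians, and Martini, M\"uller and Nicolussi Golo \cite{MMN} for sub-Laplacians. The latter authors ask whether this necessary condition is also sufficient. The natural guess in our setting is therefore $\sigma_k>3/2$. We prove this for homogeneous polynomials and disprove it in general.

We say that $P$ satisfies condition (H) if there is a constant $C$ such that every closed disc in $\C$, of radius $R$ say, carries a smooth real vector field $Y$ with
\begin{equation}\tag{H}
\dv\bigl((\Delta P)Y\bigr)=\Delta P,\qquad |Y|\le CR,\qquad |\nabla Y|\le C .
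\end{equation}
By Lemma \ref{fields}, this holds for tube domains, where $P=P(\Re z)$. It also holds when $\Delta P\gtrsim(1+|z|)^{Q-4}$, which is an open dense condition on subharmonic polynomials of a given degree. For $2\le q<\infty$, put
\[
s_q(P)=\begin{cases}
3/2&\text{if $\Delta P$ is homogeneous,}\\
3/2+1/q&\text{if $\Delta P$ is not homogeneous and (H) holds,}\\
(Q-1)/2+1/q&\text{otherwise.}
\end{cases}
\]
Note that $s_2(P)\le Q/2$. Fix a nonzero $\eta\in C_c^\infty(0,\infty)$. We write $W^{(\sigma_k),2}$ for the product Sobolev space with norm $\|\prod_k(1+\xi_k^2)^{\sigma_k/2}\widehat F\|_2$. Given $m:[0,\infty)^n\to\C$ and $S\subset\{1,\dots,n\}$, let $m_S$ be the function on $(0,\infty)^S$ obtained by setting the other variables equal to $0$. We always assume that each $m_S$ is continuous.

\begin{theorem}\label{main}
Let $\sigma_k>s_2(P^{(k)})$ for $k=1,\dots,n$. Suppose that, for every nonempty $S$,
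\begin{equation}\label{cond}
\sup_{t\in(0,\infty)^S}\Bigl\|\prod_{k\in S}\eta(\lambda_k)\;m_S\bigl((t_k\lambda_k)_{k\in S}\bigr)\Bigr\|_{W^{(\sigma_k)_{k\in S},2}}<\infty .
\end{equation}
Then $m(\Box_b^{(1)},\dots,\Box_b^{(n)})$ is bounded on $L^p(\widetilde M)$ for $1<p<\infty$. In particular, $\sigma_k>Q_k/2$ always suffices, and $\sigma_k>3/2$ suffices when $P^{(k)}$ is homogeneous.
\end{theorem}

\begin{theorem}\label{one}
Let $2\le q<\infty$ and $\sigma>s_q(P)$. If $\sup_{t>0}\|\eta\,m(t\,\cdot)\|_{W^{\sigma,q}}<\infty$, then $m(\Box_b)$ is of weak type $(1,1)$ and bounded on $L^p(M)$ for $1<p<\infty$. Hence the corresponding $W^{\sigma,\infty}$ condition suffices when $\sigma>(Q-1)/2$, and when $\sigma>3/2$ if \textup{(H)} holds.
\end{theorem}

By \cite[Theorem 1.4]{Ma}, the number $3/2$ cannot be lowered in either theorem. Without some hypothesis on $P$, the order of smoothness has to depend on $P$.

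\begin{theorem}\label{counter}
Let $1<p<\infty$, $p\ne2$, and $s\in\N$. There are a subharmonic, nonharmonic polynomial $P$ and a function $m\in C^s(0,\infty)$, with
\begin{equation}\label{mihlin}
\max_{0\le j\le s}\ \sup_{\lambda>0}|\lambda^jm^{(j)}(\lambda)|<\infty
\end{equation}
and $m(0)=0$, such that $m(\Box_b)$ is unbounded on $L^p(M)$. The same statement holds for the sub-Laplacian on $M$, and for $-X_1^2-X_2^2$, where $X_1,X_2$ are suitable smooth, divergence-free, bracket-generating vector fields on the three-dimensional torus.
\end{theorem}

Thus the question in \cite{MMN} has a negative answer even on compact manifolds. The theorem does not decide that question for stratified groups.

\begin{remark}
Theorem \ref{main} concerns $L^p$ boundedness. We do not claim the pointwise kernel bounds of \cite{CCHL} at our lower regularity. Nor do we determine the exact threshold for every $P$, or claim that $Q/2$ is the best bound in terms of the degree.
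\end{remark}

\begin{remark}
By the divergence theorem, (H) fails if $\Delta P$ vanishes on the boundary of a bounded region. In our examples there are many such regions, and the integrals of $\Delta P$ over them are rationally independent. After a Fourier transform in $\Re w$, these integrals become magnetic fluxes, and the spectrum oscillates with many independent frequencies.
\end{remark}

Section 2 collects the known facts that we use. Section 3 contains the kernel estimates. As in \cite{He}, the gain comes from a weighted $L^2$ estimate; we obtain ours from a commutator with an approximate generator of dilations. Theorems \ref{main} and \ref{one} are proved in Section 4. Section 5 constructs quasimodes, and Section 6 deduces Theorem \ref{counter}.

We write $f\lesssim g$ if $f\le Cg$, where $C$ may depend on the polynomials and on fixed exponents, and $f\sim g$ if $f\lesssim g\lesssim f$. Also $\langle x\rangle=(1+x^2)^{1/2}$ and $D=-i\partial$.

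\section{Preliminaries}

Identify $M$ with $\R^2_z\times\R_t$, with Lebesgue measure. Put $B=\Delta P\ge0$ and $A=(-\partial_2P,\partial_1P)$, so that $\operatorname{curl}A=B$. Define
\[
X_j=\partial_j-A_j\partial_t,\qquad \Pi_j=-iX_j,\qquad T=-i\partial_t .
\]
Then $[\Pi_1,\Pi_2]=iBT$. Up to a constant factor, the Kohn Laplacian of \cite{NS,St} is
\[
\Box_b=(\Pi_1-i\Pi_2)(\Pi_1+i\Pi_2)=\Pi_1^2+\Pi_2^2-BT,
\]
and the sub-Laplacian is $\Pi_1^2+\Pi_2^2$. Let $\pi$ be the Szeg\H o projection onto $\ker\Box_b$, let $\rho$ be the control distance, and let $V(x,r)$ be the volume of a $\rho$-ball. We use the self-adjoint operator
\[
\D=\begin{pmatrix}0&\Pi_1-i\Pi_2\\ \Pi_1+i\Pi_2&0\end{pmatrix}=\gamma_1\Pi_1+\gamma_2\Pi_2 ,
\]
where the $\gamma_j$ are constant matrices. Its square is diagonal, and the entries are $\Box_b$ and its complex conjugate.

\begin{proposition}[\cite{NS,St}]\label{known}
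The following hold.
\begin{enumerate}
\item[(i)] The group $e^{is\D}$ preserves $C_c^\infty$ and enlarges supports by at most $|s|$ in the distance $\rho$.
\item[(ii)] The projection $\pi$ is a Calder\'on--Zygmund operator, and $\|X_jf\|_2\lesssim\|\Box_b^{1/2}f\|_2$ when $\pi f=0$.
\item[(iii)] If $\psi$ is an even Schwartz function and $\psi(0)=0$, then for all $r>0$ the kernel of $\psi(r\sqrt{\Box_b})$ satisfies
\[
|X_x^\alpha X_y^\beta K(x,y)|\lesssim_{\alpha,\beta} r^{-|\alpha|-|\beta|}V(x,r)^{-1/2}V(y,r)^{-1/2}.
\]
\end{enumerate}
\end{proposition}

Part (i) is finite propagation speed, with $\rho$ multiplied by a constant if necessary. The inequality in (ii) holds because the relative inverse $\widetilde\Box_b^{-1}$ is a nonisotropic smoothing operator of order $2$, so that $X_j\widetilde\Box_b^{-1}X_j$ is bounded on $L^2$. Part (iii) follows from \cite[Proposition 4.6]{St} and the Cauchy--Schwarz inequality. Polynomial domains are covered by \cite[Section 8]{St}.

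\subsection*{Normalisation}
Fix $y=(z^0,t^0)\in M$ and $r>0$, and put $\ell=r^2\max_{|z-z^0|\le r}B$. Then $V(y,r)\sim r^2\ell$. A substitution $(z,t)\mapsto(z^0+rz,t^0+\ell t+c(z))$, with a suitable real polynomial $c$, reduces matters to the case
\begin{equation}\label{normal}
y=0,\qquad r=1,\qquad \max_{|z|\le1}B=1,\qquad A=\sum_{i=0}^{Q-4}\frac{B_i(z)}{i+2}\,z^\perp .
\end{equation}
Here $B_i$ is the homogeneous part of $B$ of degree $i$, and $z^\perp=(-z_2,z_1)$. The substitution preserves condition (H) and the $L^1$ norms of kernels. The coefficients of $B$ are now bounded, so the ball of radius $R\ge1$ about $0$ lies in $\{|z|\lesssim R,\ |t|\lesssim R^{Q-2}\}$. All constants below are independent of $y$ and $r$.

Let $\Bump_j$ be the set of smooth $\C^2$-valued functions supported in the closed unit $\rho$-ball about $0$, with $C^j$ norm at most $1$. On this ball $\sum_\alpha|\partial^\alpha B|^2\sim1$. Hence $\partial_t$ is a combination of the commutators $(\partial^\alpha B)\partial_t$ of $X_1$ and $X_2$, with uniformly smooth coefficients. It follows that, if $\widehat\psi$ is supported in $[-1,1]$ in Proposition \ref{known}(iii), then the normalised functions $K(\cdot,y)$ and $X_yK(\cdot,y)$, regarded as first components, belong to $C_j\Bump_j$ for every $j$.

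Fix a small $\epsilon>0$. With $\widehat u$ denoting the Fourier transform in $t$, set
\[
\|u\|_*^2=\iint|\widehat u(z,\tau)|^2|\tau|^{\epsilon-1}\,dz\,d\tau .
\]
Since $\D$ commutes with translations in $t$, it is also self-adjoint for this norm. Clearly $\|b\|_*\lesssim1$ on $\Bump_0$. If $G$ is the Fourier transform of a compactly supported integrable function and $b\in\Bump_1$, then $(G(\D)-G(0))b$ is orthogonal to $\ker\D$. Applying Proposition \ref{known}(ii) to its dyadic pieces in $\tau$ gives
\begin{equation}\label{maximal}
\|\Pi_jG(\D)b\|_*\lesssim\|G(\D)\D b\|_*+|G(0)| .
\end{equation}

\section{Functional calculus}

For a real vector field $Y(z)$ and a real function $c(z)$ with $c(0)=0$, define
\[
\Gamma=Y\cdot\Pi+(t-c(z))T .
\]
A direct computation shows that
\begin{equation}\label{comm}
[\D,\Gamma]=-i\sum_{j,l}(\partial_jY_l)\gamma_j\Pi_l+i\sum_jE_j\gamma_jT,\qquad E=A+\nabla c-BY^\perp .
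\end{equation}
Now $\operatorname{curl}E=B-\dv(BY)$. Whenever $\dv(BY)=B$ on a disc, we choose $c$ so that $E=0$ there. The first lemma supplies such fields. It is stated in the original coordinates, and its conclusions are invariant under normalisation.

\begin{lemma}\label{fields}
\textup{(i)} Condition \textup{(H)} holds if $B$ depends only on $z_1$, or if $B\gtrsim(1+|z|)^{Q-4}$.

\textup{(ii)} Let $B$ be homogeneous and $z^0\in\R^2$. There are $\rho_1,\rho_2\ge0$ such that, for each $R>0$, there are $\kappa\in[1/Q,1/2]$ and a field $Y$ on $\{|z-z^0|\le R\}$ with $\dv(BY)=B$, $|\partial^\alpha Y|\lesssim_\alpha R^{1-|\alpha|}$, and
\[
R^{-1}|Y(z^0)|+|\nabla Y-\kappa I|\lesssim\sum_{i=1,2}\min(R/\rho_i,\rho_i/R).
\]
The constants are independent of $z^0$ and $R$. In particular, \textup{(H)} holds.
\end{lemma}

\begin{proof}
Where $B>0$, the equation $\dv(BY)=B$ is solved by
\[
Y^{a}(z)=\frac{z-a}{B(z)}\int_0^1B(a+s(z-a))\,s\,ds,\qquad a\in\R^2 .
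\]
For (i), consider the disc with centre $z^0$ and radius $R$. In the first case take $Y=(0,z_2-z_2^0)$. In the second, $|\nabla B|\lesssim B/(1+|z|)$; take $Y^{z^0}$ if $2R\le1+|z^0|$, and $Y^0$ otherwise.

For (ii), if $B$ is constant, take $Y^{z^0}$. Otherwise let $\rho_1=\dist(z^0,\{B=0\})$ and $\rho_2=|z^0|$, and fix a small $c>0$. If $R\ge c^2\rho_2$, take $Y=z/(Q-2)$ and use Euler's identity.

Suppose that $R\le c\rho_1$. Since $B$ is a product of real linear forms and definite quadratic forms, $B\sim B(z^0)$ and $|\partial^\alpha B|\lesssim\rho_1^{-|\alpha|}B$ on the disc. So $Y^{z^0}$ works, with $\kappa=1/2$.

In the remaining case, $c\rho_1<R<c^2\rho_2$, the disc is close to a line on which $B$ vanishes. Rotate so that this line is $z_2=0$. Then $B=z_2^j\beta$, where $|\beta|\sim|\beta(z^0)|>0$ and $|\partial^\alpha\beta|\lesssim\rho_2^{-|\alpha|}|\beta|$ within distance $3c\rho_2$ of $z^0$. Take $\kappa=1/(j+2)$, $Y_1=\kappa(z_1-z_1^0)$ and
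\[
Y_2=\frac{z_2}{\beta(z)}\int_0^1s^j\bigl[(1-\kappa)\beta-Y_1\partial_1\beta\bigr](z_1,sz_2)\,ds .
\]
Then $\dv(BY)=B$, $|Y(z^0)|\lesssim\rho_1$ and $\nabla Y=\kappa I+O(R/\rho_2)$. The bounds on higher derivatives follow from the formula.
\end{proof}

In the rest of this section we assume \eqref{normal}, and $N\ge1$.

\begin{lemma}\label{L1}
If $K\in C_c^\infty$ is supported in the $\rho$-ball of radius $2N$ about $0$, then
\[
\|K\|_1^2\lesssim N^{2+Q\epsilon}\,\|K\|_*\bigl(\|K\|_*+\|(t-c(z))TK\|_*\bigr).
\]
\end{lemma}

\begin{proof}
Fix $z$, put $k(t)=K(z,t+c(z))$, and use $\|\cdot\|_*$ also for functions of $t$ alone. Let $a^2=\|k\|_*(\|k\|_*+\|tk'\|_*)$. By the inequality $\|f\|_1^2\lesssim\|\widehat f\|_2\|\widehat f\,'\|_2$, the smooth dyadic piece of $k$ with frequencies $|\tau|\sim2^j$ has $L^1$ norm $O(2^{-j\epsilon/2}a)$. Sum this over $2^j\ge N^{-Q}$. The remaining piece has $L^2$ norm $O(N^{-Q(1-\epsilon)/2}a)$, and it need only be integrated over an interval of length $O(N^Q)$. Thus $\|k\|_1\lesssim N^{Q\epsilon/2}a$. Now integrate over $|z|\lesssim N$ and use H\"older's inequality.
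\end{proof}

The next result replaces the missing Plancherel theorem. Its proof is a variant of Mourre's differential inequality \cite{Mo}, with a conjugate operator that changes with the scale. Let $I=\{x\in\R:1/4\le|x|\le4\}$.

\begin{proposition}\label{planch}
Suppose that $\Delta P$ is homogeneous before normalisation. There is $j=j(\epsilon)$ such that, if $b\in\Bump_j$ and $\widehat G$ is supported in $[-N,N]$, then
\[
\|G(\D)b\|_*\lesssim N^{9\epsilon}\|G\|_2+\sup_{x\notin I}|G(x)| .
\]
\end{proposition}

\begin{proof}
Fix a real $\lambda$ with $1/8\le|\lambda|\le8$. For $1\le R\le N$ put $\zeta=\lambda+i/R$ and
\[
M_j(R)=\sup_{b,b'\in\Bump_j}|\langle(\D-\zeta)^{-1}b,b'\rangle_*| .
\]
The support condition on $\widehat G$ gives $|G(x)|^2\lesssim\int|G(\lambda)|^2\Im(x-\lambda-i/N)^{-1}d\lambda$. For $x\in I$, the values of $\lambda$ outside the above range contribute $O(\|G\|_2^2)$. So it suffices to prove that $M_j(N)\lesssim N^{18\epsilon}$ for some $j$.

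We have $M_j(R)\lesssim R$, and $\|(\D-\zeta)^{-1}b\|_*^2\le RM_j(R)$ for $b\in\Bump_j$. By the resolvent identity,
\begin{equation}\label{crude}
M_j(R')\le2(R'/R)M_j(R)\qquad(R'\ge R).
\end{equation}
Let $\rho_1,\rho_2$ be the numbers in Lemma \ref{fields}(ii), in the normalised coordinates. Call $R$ \emph{good} if it is not within a factor $N^{3\epsilon}$ of any of $1,\rho_1,\rho_2$. For good $R$, apply that lemma on a disc of radius $CN^\epsilon R$. It gives an operator $\Gamma$ with
\[
[\D,\Gamma]=-i\kappa\D+O(N^{-\epsilon})\Pi,\qquad 1+|Y(0)|\lesssim N^{-\epsilon}R .
\]
The formal adjoint $\Gamma^*$ for $\langle\cdot,\cdot\rangle_*$ is $\Gamma-i\dv Y$ plus a constant. Hence $\Gamma$ and $\Gamma^*$ map $\Bump_j$ into $CN^{-\epsilon}R\,\Bump_{j-1}$.

Take $b,b'\in\Bump_j$ and $f(\zeta)=\langle(\D-\zeta)^{-1}b,b'\rangle_*$. Define
\[
u=i\int_0^{N^\epsilon R}e^{-is(\D-\zeta)}b\,ds,\qquad
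u'=-i\int_0^{N^\epsilon R}e^{is(\D-\bar\zeta)}b'\,ds .
\]
These functions are supported over the disc on which $\Gamma$ is defined. They equal $(\D-\zeta)^{-1}b$ and $(\D-\bar\zeta)^{-1}b'$, up to terms containing the factor $e^{-N^\epsilon}$. Such terms are negligible below, since $\|\Gamma e^{is\D}b\|_*\lesssim N^2$ for $|s|\le N^\epsilon R$, by Duhamel's formula and \eqref{maximal}. Therefore
\[
\langle[\D,\Gamma]u,u'\rangle_*=\langle u,\Gamma^*b'\rangle_*-\langle\Gamma b,u'\rangle_*+O(1),
\qquad \langle\D u,u'\rangle_*=f+\zeta f'+O(1).
\]
Also $\|\Pi u\|_*\lesssim\|u\|_*+1$ by \eqref{maximal}. These relations give $|f'(\zeta)|\lesssim N^{-\epsilon}R(M_{j-1}(R)+1)$, that is,
\[
|R\,\partial_Rf(\lambda+i/R)|\lesssim N^{-\epsilon}(M_{j-1}(R)+1).
\]
On an interval $[R_0,R_1]$ of good values, we deduce that
\[
\sup M_j\le M_j(R_0)+CN^{-\epsilon}(\log N)(\sup M_{j-1}+1).
\]
Iterate this $l>2/\epsilon$ times, using $M_j\lesssim N$ and the fact that $M_j$ decreases with $j$. The result is $M_{j+l}(R_1)\lesssim M_j(R_0)+1$. The values that are not good form at most three intervals. By \eqref{crude}, crossing them costs a total factor $O(N^{18\epsilon})$. Since $M_j(1)\lesssim1$, the proof is complete.
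\end{proof}

\begin{proposition}\label{kernel}
Let $2\le q<\infty$ and $\sigma>s_q(P)$, and let $\epsilon$ be small enough. If $F$ is supported in $[1/2,2]$, then for all $r>0$ and $y\in M$, the kernel $K$ of $F(r\sqrt{\Box_b})$ satisfies
\[
\int_M\bigl(|K(x,y)|+r|X_yK(x,y)|\bigr)\Bigl(1+\frac{\rho(x,y)}r\Bigr)^{\epsilon}dx\lesssim\|F\|_{W^{\sigma,q}} .
\]
\end{proposition}

\begin{proof}
Normalise as in \eqref{normal}, extend $F$ evenly, and assume that $\|F\|_{W^{\sigma,q}}=1$. In the homogeneous case we may take $q=2$. Choose $\psi$ as in Proposition \ref{known}(iii), with $\widehat\psi$ supported in $[-1,1]$ and $\psi\ne0$ on $I$. The functions to be estimated have the form $(F/\psi)(\D)b$, where $b\in C_j\Bump_j$ for every $j$.

Take a Littlewood--Paley decomposition $F/\psi=\sum F_N$ over $N=1,2,4,\dots$, with $F_N(x)=\int_{-N}^Ng(s)e^{isx}ds$ and $\|F_N\|_q\lesssim N^{-\sigma}$. At any fixed positive distance from the support of $F$, both $F_N$ and $F_N'$ decay rapidly in $N$ and $x$. For $0<|v|\le N$ put
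\[
G_v(x)=\int_{s/v>1}g(s)e^{i(s-v)x}ds .
\]
We claim that, for some $j$, every $G\in\{F_N\}\cup\{G_v\}$ and every $b'\in\Bump_j$,
\begin{equation}\label{NN}
\|G(\D)b'\|_*+|G(0)|\lesssim\mathcal N:=\begin{cases}N^{9\epsilon-\sigma}&\text{in the homogeneous case,}\\ N^{1/q-\sigma}&\text{otherwise, with }j=0.\end{cases}
\end{equation}
Indeed, $\|G\|_q\lesssim N^{-\sigma}$ by M.~Riesz's theorem, and Bernstein's inequality gives the second bound. Up to modulations, $G_v$ is a combination of $F_N$ and the Hilbert transform of $e^{-ivx}F_N$. So $|G_v|\lesssim\|F_N\|_1+N^{-\sigma}\lesssim N^{-\sigma}$ outside $I$, and Proposition \ref{planch} gives the first bound.

We now choose $\Gamma$ on the disc $|z|\le CN$. Under (H) we take $E=0$, using Lemma \ref{fields}(ii) in the homogeneous case. Otherwise we take $Y=z/(Q-2)$ and $c=0$. The terms of top degree in $E$ then cancel, by \eqref{normal}, and $|E|\lesssim N^{Q-4}$. In every case $\D b$, $Tb$ and $N^{-1}\Gamma b$ lie in $C\Bump_j$, with $j$ as in \eqref{NN}. Put $K_N=F_N(\D)b$. By Duhamel's formula,
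\[
\Gamma K_N=F_N(\D)\Gamma b-i\int_{-N}^N\operatorname{sgn}(v)\,e^{iv\D}[\D,\Gamma]G_v(\D)b\,dv .
\]
From \eqref{maximal}, \eqref{comm} and \eqref{NN},
\[
\|(t-c)TK_N\|_*\le\|\Gamma K_N\|_*+\|Y\cdot\Pi K_N\|_*\lesssim N(1+\sup|E|)\,\mathcal N .
\]
The function $K_N$ is supported in the ball of radius $2N$. Lemma \ref{L1} yields
\[
\|K_N\|_1\lesssim N^{3/2+Q\epsilon/2}(1+\sup|E|)^{1/2}\mathcal N\lesssim N^{s_q(P)-\sigma+(Q+9)\epsilon}.
\]
Multiply by $N^\epsilon$ and sum over $N$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{one}}

\begin{proof}[Proof of Theorem \ref{one}]
By Proposition \ref{known}(ii) we may assume that $m(0)=0$. Decompose $m$ smoothly into pieces supported where $\lambda\sim2^j$, and let $K_j$ be the corresponding kernels. With $a=2^{j/2}\rho(y,y')$, Proposition \ref{kernel} gives
\begin{equation}\label{horm}
\int_{\rho(x,y)>2\rho(y,y')}|K_j(x,y)-K_j(x,y')|\,dx\lesssim\min(a,a^{-\epsilon}).
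\end{equation}
Summing in $j$ gives H\"ormander's condition. The Calder\'on--Zygmund theorem and duality prove the first assertion. For the second, take $q$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use a discrete form of Stein's square function method \cite[Chapter IV]{Ste}. By duality, we may suppose that $p\ge2$. Choose a real $\vartheta\in C_c^\infty(1/2,2)$ with $\sum_j\vartheta(2^{-j}\lambda)^3=1$ for $\lambda>0$. On one factor, with $\sigma>s_2(P)$, define
\[
Uf=\bigl(\pi f,(\vartheta(2^{-j}\Box_b)f)_{j\in\Z}\bigr),\qquad
Sf=\bigl(\pi f,(\langle l\rangle^{-\sigma}e^{il2^{-j}\Box_b}\vartheta(2^{-j}\Box_b)f)_{j,l\in\Z}\bigr).
\]
By Theorem \ref{one} and Khinchin's inequality, $U$ maps $L^{p'}$ to $L^{p'}(\ell^2)$.

We claim that $S$ maps $L^p$ to $L^p(\ell^2)$. This is clear for $p=2$. Omit the component $\pi$, and restrict $j$ and $l$ to finite sets. For a unit vector $a=(a_{j,l})\in\ell^2$, the operator $f\mapsto S^*(af)$ has multiplier
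\[
\sum_j\vartheta(2^{-j}\lambda)\sum_la_{j,l}\langle l\rangle^{-\sigma}e^{-il2^{-j}\lambda}.
\]
Its dyadic pieces are bounded in $W^{\sigma,2}$, so its kernel satisfies H\"ormander's condition uniformly in $a$, by \eqref{horm}. This is all that is needed to estimate the bad part in the Calder\'on--Zygmund decomposition of an $\ell^2$-valued function. Hence $S^*$ is of weak type $(1,1)$, and the claim follows by interpolation and duality.

By the Marcinkiewicz--Zygmund theorem, these bounds extend to functions with values in a Hilbert space. So they hold for $\mathbf U=\bigotimes_kU^{(k)}$ and $\mathbf S=\bigotimes_kS^{(k)}$ on $\widetilde M$. For $j\in\Z^n$, expand $\prod_k\vartheta(\lambda_k)\,m(2^{j_1}\lambda_1,\dots,2^{j_n}\lambda_n)$ in a Fourier series on $(0,2\pi)^n$, with coefficients $c_{j,l}$. Put $w_l=\prod_k\langle l_k\rangle^{\sigma_k}$. By \eqref{cond}, $\sup_j\sum_l|c_{j,l}|^2w_l^2<\infty$. Hence
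\[
\mathbf m:(a_{j,l})\mapsto\Bigl(\sum_lc_{j,l}w_la_{j,l}\Bigr)_j
\]
is bounded between the $\ell^2$ spaces. On the components that involve some of the projections $\pi^{(k)}$, define $\mathbf m$ in the same way after setting those $\lambda_k$ equal to $0$. Then $m(\Box_b^{(1)},\dots,\Box_b^{(n)})=\mathbf U^*\mathbf m\,\mathbf S$, and the theorem follows.
\end{proof}

\section{Quasimodes near a lemniscate}

The notation of the last two sections is independent of that of Sections 3 and 4. On functions $e^{-i\tau t}\omega(z)$ with $\tau>0$, our operators act by
\[
H_\tau=(D+\tau A)^2+\varepsilon\tau B,
\]
where $\varepsilon=1$ for $\Box_b$ and $\varepsilon=0$ for the sub-Laplacian. States of low energy concentrate near the zeros of $B$, as in \cite{Mon}. We arrange that they travel along one-way paths joined at saddle points, in the manner of the network model of Chalker and Coddington \cite{CC}.

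Fix integers $n\ge4$ and $k\ge2$, and let $f(z)=1-z^n$. The curve $|f|=1$ bounds $n$ petals $D_1,\dots,D_n$, which meet at the origin. Near this curve write $f=e^{iw}$, with $w=u+iv$, and put
\[
W(v)=\frac{v^{2k+1}}{2k+1},\qquad A_0=-W(v)\,du,\qquad B_0=v^{2k}|f'/f|^2 .
\]
The form $A_0$ is smooth, vanishes on the curve, and has curl $B_0$. For small $h>0$ let $\tau_0=h^{-2k-2}$ and $O_h=\{z:|v|<h^{1/2}\}$. Given a smooth closed real $1$-form $\alpha$ on $O_h$, set
\[
H^\alpha=(D+\tau_0A_0+\alpha)^2+\varepsilon\tau_0B_0,\qquad\theta_j=\oint_{\partial D_j}\alpha .
\]

\begin{proposition}\label{quasi}
For small $h$ there is an interval $J$ of length $\sim h$, lying in a fixed compact subset of $(0,\infty)$, with the following property. For each $E\in J$ there is a function
\begin{equation}\label{Psi}
\Psi(\theta)=\gamma+2\sum_{j=1}^n\arg(1-re^{i\theta_j}),\qquad\gamma\in\R,\quad r\in\C,\quad\tfrac14\le|r|^2\le\tfrac34,
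\end{equation}
such that, whenever $\dist(\Psi(\theta),2\pi\Z)\le2h^{20}$, there is $\omega\in C_c^\infty(O_h)$ with $\|\omega\|_2=1$ and $\|(h^2H^\alpha-E)\omega\|_2\lesssim h^{18}$.
\end{proposition}

The proof needs two lemmas. On $L^2(\R_y)$ consider
\[
\A(\xi)=D_y^2+(\xi-W(y))^2+\varepsilon W'(y).
\]
Let $\nu(\xi)<\nu_2(\xi)$ be its two lowest eigenvalues, and $\varphi_\xi>0$ its normalised ground state. Let $\bar y(\xi)$ be smooth, odd and increasing, with $W(\bar y(\xi))=\xi$ for $|\xi|\ge1$. Put $\Lambda=\langle y-\bar y(\xi)\rangle$. For $\varepsilon=0$, the uniqueness of the minimum in the next lemma is due to Fournais and Persson Sundqvist \cite{FP}.

\begin{lemma}\label{band}
\textup{(i)} We have $\nu\sim\langle\bar y\rangle^{2k}$ and $\inf\nu_2/\nu>1$, and $\nu\Lambda^2\lesssim\A$ as quadratic forms.

\textup{(ii)} The function $\nu$ attains its minimum only at $0$, and $\nu''(0)>0$.
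\end{lemma}

\begin{proof}
For $|\xi|\ge1$ we have $|W(y)-\xi|\gtrsim\bar y^{2k}|y-\bar y|$. Substitute $y=\bar y+|\bar y|^{-k}s$. As $|\xi|\to\infty$, the potential of $\bar y^{-2k}\A$ tends locally uniformly to $s^2+\varepsilon$ and stays above $cs^2$. So its two lowest eigenvalues tend to $1+\varepsilon$ and $3+\varepsilon$. These facts, with continuity for bounded $\xi$, prove (i).

For (ii), write $\varphi=\varphi_0$, which is even. The function $b=-(\varphi'+W\varphi)e^{-\int_0^yW}$ vanishes at $0$ and at $+\infty$, and
\[
b'=\bigl(\nu(0)-(1+\varepsilon)y^{2k}\bigr)\varphi\,e^{-\int_0^yW}.
\]
On $(0,\infty)$ this changes sign once, from positive to negative. So $b>0$, that is, $W\varphi<-\varphi'$ there. It follows that the even function $\beta=\varphi^{-2}\int_y^\infty W\varphi^2$ satisfies $0<\beta<1/2$. Write $\varphi_\xi=\varphi F$ and integrate by parts:
\[
\nu(\xi)-\nu(0)=\int(F'^2-4\xi\beta FF'+\xi^2F^2)\varphi^2\,dy\ge\xi^2\int(1-4\beta^2)\varphi_\xi^2\,dy .
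\]
The last integral is positive and continuous in $\xi$.
\end{proof}

We write $\Op$ for the $h$-Weyl quantisation and $\#$ for the composition of symbols \cite{Z}. All families of functions are polynomially bounded in $1/h$, and microlocal identities are understood modulo $O(h^\infty)$. We quote the following from the one-dimensional theory.

\begin{lemma}[\cite{HS,CP1,CP2}]\label{micro}
Let $q\sim q_0+hq_1+\cdots$ be a real classical symbol on an open subset of $T^*\R$.

\textup{(i)} Along a compact arc of $\{q_0=0\}$ on which $dq_0\ne0$, the microlocal solutions of $\Op(q)c=0$ are the multiples $ac_0$ of one WKB solution $c_0$. If $\chi$ rises from $0$ to $1$ along the arc in the direction of the Hamilton flow, then the flux $\frac ih\langle[\Op(q),\Op(\chi)]c,c\rangle$ does not depend on $\chi$. We normalise $c_0$ so that the flux is $|a|^2$; then $c_0$ has local $L^2$ norm $\sim1$. We call $a$ the amplitude.

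\textup{(ii)} Near a nondegenerate saddle point $x$ of $q_0$ with $q_0(x)=0$, there is a unique microlocal solution with given amplitudes on the two incoming branches. The two outgoing amplitudes are obtained from them by a unitary matrix. In each row, the squared moduli of the entries are $(1+e^{\pm2\pi\varkappa})^{-1}+o(1)$, where $\varkappa=q_1(x)|\det q_0''(x)|^{-1/2}$.

These statements are uniform for smooth families of symbols with compact parameter set.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{quasi}]
\emph{Step 1: passage to a strip.}
Cutting $O_h$ along $u\in2\pi\Z$ gives $n$ copies $S_j$ of the strip $\{0<u<2\pi,\ |v|<h^{1/2}\}$, one along each petal. For $v>0$, the right end of $S_j$ is attached to its own left end. For $v<0$, it is attached to the left end of $S_{j+1}$, with indices modulo $n$. The conformal factor is the same on all strips:
\[
g(u,v)=|dz/dw|^2=n^{-2}e^{-2v}|1-e^{iw}|^{-a},\qquad a=2-2/n .
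\]
We remove $\alpha$ by a change of gauge on each $S_j$. This introduces the factor $e^{-i\theta_j}$ in both matching conditions at the right end of $S_j$. With $v=hy$,
\begin{equation}\label{strip}
h^2H^\alpha-E=g^{-1}\bigl(\A(hD_u)-Eg(u,hy)\bigr).
\end{equation}

Define $\delta$ by $(\delta/h)^{2k}=\delta^{-a}$. Then $h\ll\delta\ll h^{1/2}$, and $\hbar=h/\delta$ is a positive power of $h$. Let $c_1$ be a small constant. We replace $g$ by a smooth function $G\ge0$ that is $2\pi$-periodic in $u$ and has the following properties for $|u|\le\pi$. It equals $g$ if $|w|\ge c_1\delta$ and $|v|\le1/2$. It is $O((|w|+c_1\delta)^{-a})$, and is comparable to this bound for $|v|\le1/2$, with constants independent of $c_1$. Finally, $|\partial^\beta G|\lesssim_{\beta,c_1}\delta^{-|\beta|}(|u|+\delta)^{-a}$. Put
\[
\mathcal P=\A(hD_u)-EG(u,hy),\qquad G_0=G(u,h\bar y(\xi)),\qquad q^\circ=1-EG_0/\nu(\xi).
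\]
Where $|q^\circ|<1/2$, we have $G_0\sim\langle\bar y\rangle^{2k}$. This forces first $h\langle\bar y\rangle\lesssim\delta$ and then $G_0\lesssim\delta^{-a}$. Thus, if $c_1$ is small enough, on this set and for $|u|\le\pi$,
\begin{equation}\label{geom}
h|\bar y|\lesssim\delta,\qquad|u|+h|\bar y|\ge10c_1\delta,\qquad\nu\sim(|u|+\delta)^{-a}\lesssim h^{-2}.
\end{equation}

Take $E=E_0+h\mu$, where $E_0=\nu(0)/g(\pi,0)$ and $\mu$ is bounded. Away from $u\in2\pi\Z$, the principal part of $q^\circ$ is
\[
q_0=1-E_0g(u,0)/\nu(\xi).
\]
On $(0,2\pi)$, the function $g(u,0)$ has a unique, nondegenerate minimum at $\pi$. By Lemma \ref{band}(ii), $(\pi,0)$ is a nondegenerate saddle of $q_0$. For a small fixed $d>0$, the zero set of $q_0$ over $|u-\pi|\le2d$ consists of the four branches that meet there. The flow moves to the right on the upper branches and to the left on the lower ones. Fix $c_2\in(0,1/2)$ so small that $\nu_2\ge(1+2c_2)\nu$, and $q^\circ(u,0)<-2c_2$ for $|u|\le\pi-d/2$. Let $\Omega=\{|q^\circ|<c_2\}$. Over $|u|\le\pi-d/2$, the set $\Omega$ splits into an upper part and a lower part, both separated from $\xi=0$.

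\medskip
\emph{Step 2: a scalar equation.}
We solve a Grushin problem, in the manner of \cite{HS}. Let $\mathcal S$ be the class of scalar symbols with $|\partial_u^i\partial_\xi^jq|\lesssim\delta^{-i}$ for all $i,j$. After rescaling $u$, this is the usual semiclassical class with parameter $\hbar$. For functions of $y$, put
\[
\|U\|_l=\|\Lambda^lU\|_2,\qquad\|U\|_l'=\nu^{-1/2}\|\A^{1/2}\Lambda^lU\|_2 .
\]
Let $\mathcal V$ be the class of $L^2(\R_y)$-valued symbols on $\Omega$ with $\|\partial_u^i\partial_\xi^jU\|_l\lesssim\delta^{-i}$ for all $i,j,l$. Define $\mathcal U$ in the same way with $\|\cdot\|'_l$.

By Lemma \ref{band}(i), $\|U\|_{l+1}\lesssim\|U\|_l'$. Moreover
\[
\|\A^{1/2}\Lambda^lU\|_2^2=\Re\langle\A U,\Lambda^{2l}U\rangle+\|(\partial_y\Lambda^l)U\|_2^2 .
\]
Induction on $l$ and the spectral gap now give
\begin{equation}\label{reduced}
\|U\|_l'\lesssim\nu^{-1}\|(\A-\lambda)U\|_l+|\langle U,\varphi_\xi\rangle|\qquad\text{if }|\lambda-\nu|\le c_2\nu .
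\end{equation}
The operator $\partial_\xi\A=2(\xi-W)$ is bounded by $2\A^{1/2}$. So we may differentiate $\A\varphi_\xi=\nu\varphi_\xi$ repeatedly and apply \eqref{reduced}, to see that $|\partial_\xi^j\nu|\lesssim\nu$ and $\varphi_\xi\in\mathcal U$. Put $R=\nu^{1/2}\varphi_\xi$. By the same argument, the pointwise system
\begin{equation}\label{point}
(\A-EG_0)U-Rq=V,\qquad\langle U,R\rangle=b
\end{equation}
has a unique solution $(U,q)\in\nu^{-1/2}\mathcal U\times\mathcal S$ for each $(V,b)\in\nu^{1/2}\mathcal V\times\mathcal S$.

By \eqref{geom}, $|G(u,hy)-G_0|\lesssim\hbar\nu\Lambda$, with corresponding bounds on derivatives. In the expansion of a composition, each power of $h$ comes with one derivative in $u$, and so gives a factor $\hbar$. Hence $(\mathcal P\#U-R\#q,\ R^*\#U)$ differs from the left sides of \eqref{point} by an element of $\hbar(\nu^{1/2}\mathcal V\times\mathcal S)$. Iteration and asymptotic summation give $U\in\nu^{-1/2}\mathcal U$ and $q\in q^\circ+\hbar\mathcal S$, periodic in $u$, with
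\[
\mathcal P\#U=R\#q,\qquad R^*\#U=1\qquad\text{on }\Omega,\text{ modulo }O(h^\infty).
\]
Since $q=U^*\#\mathcal P\#U$ modulo $O(h^\infty)$, we may take $q$ real. Away from $u\in2\pi\Z$, we may expand $G(u,hy)$ in powers of $h$, because all moments in $y$ are controlled. So $q$ is classical there, with principal symbol $q_0$, and $q_1(\pi,0)=\text{const}-\mu/E_0$.

Cut off $U$, $R$ and $q$ by a function of $q^\circ$ that is supported in $\Omega$ and equals $1$ where $|q^\circ|\le c_2/2$. If $c$ is microlocalised in $\{|q^\circ|\le c_2/4\}$, then, modulo $O(h^\infty)$,
\begin{equation}\label{lift}
\mathcal P\Op(U)c=\Op(R)\Op(q)c,\qquad\Op(R)^*\Op(U)c=c,\qquad\|\Op(R)\|\lesssim h^{-1}.
\end{equation}

\medskip
\emph{Step 3: the saddle.}
By Lemma \ref{micro}(ii), there is a fixed interval of values of $\mu$ on which the transmission coefficient $\mathsf t$, from the upper left branch to the upper right branch, satisfies $1/4\le|\mathsf t|^2\le3/4$. This defines $J$. Let $(a^+,a^-)$ denote the amplitudes on the upper and lower branches. By unitarity, the transfer matrix from $u=\pi-d$ to $u=\pi+d$ preserves $|a^+|^2-|a^-|^2$, and its diagonal entries have modulus $1/|\mathsf t|$.

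\medskip
\emph{Step 4: the junction.}
We need a microlocal solution in the upper part of $\Omega$ over $|u|<\pi-d/2$. The symbol is not classical near $u=0$, so we argue indirectly.

Choose a real periodic symbol $\tilde q\in\mathcal S$ that equals $\pm1$ for large $\pm\xi$, as follows. Over $|u|\le\pi-d/2$, it equals $q$ on $\{\xi>0,\ |q^\circ|\le c_2/4\}$. It is elliptic elsewhere over this interval, with the sign of $q^\circ$ for $\xi>0$ and negative for $\xi\le0$. Over $|u-\pi|\le2d$, it is classical, and its principal symbol vanishes simply, on one graph that joins the two upper branches.

Let $c_0$ be the WKB solution along this graph. Let $\chi(u)$ rise from $0$ to $1$ in $|u-\pi|<d/4$, and put $s=[\Op(\tilde q),\chi]c_0$, localised to $|u-\pi|<d/3$. The operator $\Op(\tilde q)$ is self-adjoint and Fredholm on $L^2(\R/2\pi\Z)$, so it either is invertible or has a kernel. In both cases there are a unit vector $c^+$ and a scalar $\beta=O(1/h)$ such that
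\[
\Op(\tilde q)c^+=\beta s .
\]
Over $|u|<\pi-d/2$, ellipticity shows that $c^+$ is microlocalised in the upper part of $\Omega$, and it solves $\Op(q)c^+=0$ there. Along the graph, $c^+-\beta\chi c_0$ is a microlocal solution, so $c^+=(a_0+\beta\chi)c_0$ for some $a_0$. If $\chi_1(u)$ equals $1$ for $|u|\le\pi-d$ and is supported in $|u|<\pi-d/2$, then $\langle[\Op(\tilde q),\chi_1]c^+,c^+\rangle=O(h^\infty)$. So the fluxes at the two ends agree, and $|a_0|=|a_0+\beta|+O(h^\infty)$. There are two cases.
\begin{itemize}
\item If $|a_0|\le h^{20}$, then $\|\chi_1c^+\|_2\sim1$ and $\|\Op(q)\chi_1c^+\|_2\lesssim h^{21}$. We call this the trapped case.
\item Otherwise we divide by $a_0$, which preserves errors of size $O(h^\infty)$. We obtain a solution whose amplitudes at $u=\pm(\pi-d)$ have modulus $1+O(h^\infty)$.
\end{itemize}
The same argument gives a solution $c^-$ in the lower part of $\Omega$.

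\medskip
\emph{Step 5: gluing.}
All moments of $U$ in $y-\bar y(\xi)$ are bounded, and $\delta/h$ is a positive power of $1/h$. Together with \eqref{geom}, this shows that the functions $\Op(U)c$ and their first derivatives are $O(h^\infty)$ in $L^2$ where $|v|\ge h^{1/2}/2$. Likewise $\Op(U)c^\pm$ is negligible where $|u|\le3c_1\delta$ and $\pm v\le3c_1\delta$. We cut the functions off in these regions. They are then supported where $G=g$. Moreover $\Op(U)c^+$ vanishes near the half-line $\{u=0,\ v\le0\}$, so it may be placed in $O_h$ to join the right end of $S_j$ to the left end of $S_j$. Similarly, $\Op(U)c^-$ joins the right end of $S_j$ to the left end of $S_{j+1}$.

Since $g\gtrsim1$, it is enough, by \eqref{strip}, to find $\omega\ne0$ with $\|\mathcal P\omega\|\lesssim h^{18}\|\omega\|$ in $L^2(du\,dy)$. If $c^+$ or $c^-$ is trapped, then \eqref{lift} provides such an $\omega$ for every $\theta$, and any $\Psi$ will do.

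Otherwise, passing the junction multiplies the two amplitudes by unimodular constants. With Step 3, the transfer matrix over one period is therefore, modulo $O(h^\infty)$,
\[
\mathsf T=e^{i\gamma_0}\begin{pmatrix}\mathsf a&\mathsf b\\ \bar{\mathsf b}&\bar{\mathsf a}\end{pmatrix},\qquad|\mathsf a|^2-|\mathsf b|^2=1,\quad|\mathsf a|=1/|\mathsf t| .
\]
Let $a_j=(a_j^+,a_j^-)$ be the amplitudes at $u=\pi-d$ on $S_j$. The local solutions agree on their overlaps if
\[
a_j^+=e^{-i\theta_j}(\mathsf Ta_j)^+,\qquad a_{j+1}^-=e^{-i\theta_j}(\mathsf Ta_j)^- .
\]
With $\zeta_j=e^{i(\gamma_0-\theta_j)}$, these equations read
\[
a_j^+=\frac{\zeta_j\mathsf b}{1-\zeta_j\mathsf a}\,a_j^-,\qquad
a_{j+1}^-=-\frac{\bar{\mathsf a}}{\mathsf a}\cdot\frac{1-\zeta_j/\bar{\mathsf a}}{1-\bar\zeta_j/\mathsf a}\,a_j^- .
\]
Start with $a_1^-=1$. All the amplitudes are bounded, and $a_{n+1}^-=e^{-i\Psi(\theta)}$, where $\Psi$ has the form \eqref{Psi} with $r=e^{-i\gamma_0}/\mathsf a$. Patch the local solutions with a partition of unity in $u$. They agree modulo $O(h^\infty)$, apart from one mismatch of size $|e^{-i\Psi(\theta)}-1|\le2h^{20}$. By \eqref{lift}, the resulting function has $\|\mathcal P\omega\|\lesssim h^{19}$ and $\|\omega\|\gtrsim h$.
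\end{proof}

\section{Proof of Theorem \ref{counter}}

By duality we may suppose that $p<2$. Let $\mathcal L$ be $\Box_b$ or the sub-Laplacian. By the closed graph theorem, it suffices to show that $\|m(\mathcal L)\|_{p\to p}$ is not bounded by a multiple of the norm \eqref{mihlin}. Choose $n\ge4$ so that
\[
n':=\frac n3\Bigl(\frac2p-1\Bigr)>2s+2,
\]
and put $k=60n+110$, $N=h^{-20}$ and $L=N^{3n+4}$.

\subsection*{The polynomial}
Let $\beta$ be the Taylor polynomial of degree $6k$ of $x^{-1/2}(\frac12\log x)^k$ at $x=1$. The $n$ functionals $\phi\mapsto\int_{D_i}(|f|^2-1)^{6k}\phi$ are linearly independent on the real polynomials, and the positive polynomials span that space. So there are positive polynomials $\phi_1,\dots,\phi_n$ on which these functionals give an invertible matrix. Define
\[
B=|f'|^2\beta(|f|^2)^2+(|f|^2-1)^{6k}\sum_{j=1}^nt_j\phi_j,\qquad\Phi_j=\int_{D_j}B .
\]
Then $B\ge0$ for $t\in(0,1)^n$, and $B-B_0=O(|v|^{6k})$ near $|f|=1$. For almost every such $t$,
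\begin{equation}\label{dioph}
\dist(\mu\cdot\Phi,2\pi\Z)\gtrsim|\mu|^{-n-1}\qquad(\mu\in\Z^n\setminus\{0\}).
\end{equation}
Fix such a $t$, and let $P$ be a real polynomial with $\Delta P=B$.

Let $\tau_0\le\tau\le\tau_0+L$. Where $|v|\le2h^{1/2}$,
\[
|\tau B-\tau_0B_0|\lesssim Lh^k+\tau_0h^{3k}\lesssim h^{30}.
\]
Apply the Biot--Savart formula to a cutoff of this difference. It gives $\tau A=\tau_0A_0+\alpha+\alpha'$ on $O_h$, where $\alpha'$ is divergence free and $O(h^{30})$, and $\alpha$ is closed. By Stokes' theorem, the periods of $\alpha$ are $\tau\Phi_j+O(h^{30})$. The quasimodes of Proposition \ref{quasi} satisfy $\|(D+\tau_0A_0+\alpha)\omega\|_2\lesssim1/h$. Hence, for $E\in J$,
\begin{equation}\label{qm}
\dist(\Psi(\tau\Phi),2\pi\Z)\le1/N\quad\Longrightarrow\quad\|(h^2H_\tau-E)\omega\|_2\lesssim h^{18}
\end{equation}
for some unit vector $\omega$ supported in $\{|z|<2\}$.

\subsection*{The multiplier}
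Take $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$. Put
\[
F_E(x)=\phi\Bigl(\frac{x-E}{h^{16}}\Bigr),\qquad m_E(\lambda)=e^{2h^2\lambda}F_E(h^2\lambda),\qquad Z_E(\tau)=\int_{|z|<2}F_E(h^2H_\tau)(z,z)\,dz .
\]
The norm \eqref{mihlin} of $m_E$ is $O(h^{-16s})$. The function $Z_E$ is the trace of a positive operator. So $Z_E\ge0$, and $Z_E(\tau)\ge\langle F_E(h^2H_\tau)\omega,\omega\rangle\ge1/2$ under the hypothesis of \eqref{qm}.

Let $G_h$ be the kernel of $e^{h^2\Delta}$ on $\R^2$. By the Feynman--Kac--It\^o formula \cite{Si},
\begin{equation}\label{FK}
e^{-h^2H_\tau}(z',z)=G_h(z'-z)\,\mathbb E\bigl[e^{i\tau\mathsf x-\tau\mathsf y}\bigr]\qquad(\tau>0).
\end{equation}
Here $\mathsf x$ is real, $\mathsf y\ge0$, and their joint law depends on $z,z',h$ but not on $\tau$. The function $e^{i\tau\mathsf x-|\tau|\mathsf y}$ is the Fourier transform of a probability measure. Let $a_1,a_2\in C_c^\infty(0,\infty)$, write $\widehat a(t)=\int e^{-i\tau t}a(\tau)d\tau$, and set
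\[
\Theta_{j,z}(z',t)=\int e^{-i\tau t}e^{-h^2H_\tau}(z',z)\,a_j(\tau)\,d\tau .
\]
Then $\|\Theta_{j,z}\|_q\le\|G_h\|_q\|\widehat a_j\|_q$ for every $q$. By Plancherel's theorem,
\begin{equation}\label{test}
\Bigl|\int Z_E\,a_1\bar a_2\,d\tau\Bigr|=\frac1{2\pi}\Bigl|\int_{|z|<2}\langle m_E(\mathcal L)\Theta_{1,z},\Theta_{2,z}\rangle\,dz\Bigr|\lesssim h^{-2}\|m_E(\mathcal L)\|_{p\to p}\|\widehat a_1\|_p\|\widehat a_2\|_{p'} .
\end{equation}

Take a real $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$, and put $\chi_L(\tau)=\chi((\tau-\tau_0)/L)$. We have $\int_JF_E(x)\,dE\lesssim h^{16}e^{-x}$, so $\int_JZ_E(\tau)\,dE\lesssim h^{14}$ by \eqref{FK}. Since $|J|\sim h$, we may fix $E\in J$ with $L^{-1}\int Z_E\chi_L^2\lesssim h^{13}$. This fixes $\Psi$ as well. The numbers
\[
I_l=\frac1L\int Z_E(\tau)\,e^{il\Psi(\tau\Phi)}\chi_L(\tau)^2\,d\tau\qquad(l\in\Z)
\]
then satisfy
\begin{equation}\label{small}
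|I_l|\le I_0\lesssim h^{13}.
\end{equation}

\subsection*{An upper bound for $I_l$}
Let $1\le|l|\le N^2$, and expand $e^{-il\Psi(\theta)}=\sum_\mu c_\mu e^{i\mu\cdot\theta}$. The derivative of $2\arg(1-re^{i\theta})$ is $1$ minus a Poisson kernel. So its second and third derivatives have no common zero, uniformly for $1/4\le|r|^2\le3/4$. Van der Corput's lemma, applied in each variable, gives $|c_\mu|\lesssim|l|^{-n/3}$. Since $\|c\|_2=1$, we obtain $\|c\|_{p'}\lesssim|l|^{-n'}$. Also $\sum_{|\mu|>N^3}|c_\mu|=O(N^{-\infty})$.

Apply \eqref{test} with $a_1=\chi_L$ and $a_2=e^{-il\Psi(\tau\Phi)}\chi_L$. Then $\|\widehat a_1\|_p\sim L^{1/p'}$ and $\widehat a_2=\sum_\mu c_\mu\widehat\chi_L(\cdot-\mu\cdot\Phi)$. By \eqref{dioph}, the points $\mu\cdot\Phi$ with $|\mu|\le N^3$ are $cN/L$-separated. Hence $\|\widehat a_2\|_{p'}\lesssim L^{1/p}|l|^{-n'}$, and
\begin{equation}\label{upper}
|I_l|\lesssim h^{-2}|l|^{-n'}\|m_E(\mathcal L)\|_{p\to p}\qquad(1\le|l|\le N^2).
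\end{equation}

\subsection*{A lower bound}
Take a nonnegative $\kappa\in C_c^\infty(-1,1)$ with integral $1$, and put $\kappa_N(x)=\sum_l\widehat\kappa(l/N)e^{ilx}$. This function is nonnegative, has mean $1$, and is supported within $1/N$ of $2\pi\Z$.

Each summand $2\arg(1-re^{i\theta_j})$ of $\Psi$ has bounded derivative, and its range contains $[-\pi/3,\pi/3]$. So its distribution dominates a multiple of Lebesgue measure on that interval. As $n\ge4$, the distribution of $\Psi$ modulo $2\pi$ has density bounded below. Thus $\kappa_N\circ\Psi$ has mean at least $c>0$ on the torus. Its Fourier coefficients are polynomially bounded in $N$, and are negligible for $|\mu|>N^3$. For $0<|\mu|\le N^3$, \eqref{dioph} gives $L^{-1}\int e^{i\tau\mu\cdot\Phi}\chi_L^2\,d\tau=O(N^{-\infty})$. Since $Z_E\ge1/2$ on the support of $\kappa_N(\Psi(\tau\Phi))\chi_L^2$, we conclude that
\[
1\lesssim\frac1L\int Z_E(\tau)\,\kappa_N(\Psi(\tau\Phi))\,\chi_L(\tau)^2\,d\tau=\sum_l\widehat\kappa(l/N)I_l .
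\]
By \eqref{small}, the terms with $|l|\le h^{-12}$ or $|l|>N^2$ contribute $O(h)$. Applying \eqref{upper} to the other terms, we get
\[
\|m_E(\mathcal L)\|_{p\to p}\gtrsim h^{2-12(n'-1)}\ge h^{-24s-10}.
\]
This is not $O(h^{-16s})$ as $h\to0$, and the theorem is proved on $M$.

\subsection*{The torus}
The polynomial $B$ is positive off the curve $|f|=1$. Extend its restriction to $\{|z|\le3\}$ to a smooth function on $(\R/10\Z)^2$ with mean zero, whose only additional zeros are simple. Let $A$ be a smooth periodic field with this curl. The fields $X_j=\partial_j-A_j\partial_t$ on $(\R/10\Z)^2\times\R/2\pi\Z$ are divergence free and bracket generating. Take $\varepsilon=0$. The variable $\tau$ is now an integer. The quasimodes in \eqref{qm} are unchanged, and \eqref{FK} holds with the heat kernel of the flat torus. Integrals in $\tau$ become sums, and by Poisson summation the functions $\widehat a_j$ are replaced by their periodisations. Since \eqref{dioph} holds modulo $2\pi$, both the upper and the lower bound remain valid. This completes the proof of Theorem \ref{counter}. \qed

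\end{document}
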